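# Bounding the size of Diophantine tuples in rings of algebraic integers

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $K$ be an algebraic number field of degree $d$. Consider a set of $m$ nonzero integers of $K$ such that $ab+1$ is a square for any two distinct elements $a,b$ of the set. We prove that $m\le \kappa\, d(\log 2d)^4$, where $\kappa$ is an effectively computable absolute constant. We also obtain bounds for $S$-integers, for $k$-th powers, and for every finitely generated domain of characteristic zero.

## 1. The main theorem

Let $K$ be an algebraic number field of degree $d$, with ring of integers $\mathbf Z_K$. Let $S$ be a set of $s$ places of $K$ containing the archimedean ones, so that $d\le 2s$, and let $\mathbf Z_{K,S}$ be the ring of $S$-integers. For an integer $k\ge2$, we say that a set $A$ of nonzero elements of a ring has *property $D_k$* if $ab+1$ is a $k$-th power for all $a\ne b$ in $A$. A set of $m$ elements with property $D_2$ is a *Diophantine $m$-tuple*. The book [Du3] surveys the subject.

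For $\mathbf Z$, the first upper bound for $m$ is due to Dujella [Du1], and He, Togbé and Ziegler [HTZ] proved that $m\le4$. Beyond $\mathbf Z$, there is the following result of Adžaga [Ad], whose bound was later lowered by Cipu and Fujita [CF].

**Theorem 1.** *If $K$ is an imaginary quadratic field, every Diophantine $m$-tuple of $\mathbf Z_K$ satisfies $m\le42$.*

These proofs use the fact that a nonzero integer of $K$ has modulus at least $1$, which fails as soon as $K$ has two archimedean places. For a general $K$, a bound follows from Lang's conjecture, by applying [CHM] to the curves $y^2=\prod_{i=1}^5(a_ix+1)$. To our knowledge, no unconditional bound was known for any ring $\mathbf Z_K$ with infinitely many units, not even for $\mathbf Z[\sqrt2]$. Our main result provides one for every number field.

Throughout, $\kappa_1,\kappa_2,\dots$ are effectively computable positive absolute constants.

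**Theorem 2.** *Every subset $A$ of $\mathbf Z_{K,S}$ with property $D_k$ satisfies*
$$|A|\le \kappa_1\,k^2 s\,(\log ks)^4 .$$
*In particular, every Diophantine $m$-tuple of $\mathbf Z_K$ satisfies $m\le 4\kappa_1 d(\log 2d)^4$.*

Neither the discriminant nor the regulator of $K$ occurs here. Thus a single bound holds for all real quadratic fields.

Other shifts than $1$ are covered as well (see [Du2] for this problem over $\mathbf Z$).

**Corollary 3.** *Let $n$ be a nonzero element of $\mathbf Z_K$, divisible by exactly $\omega$ prime ideals. Let $A$ be a set of nonzero elements of $\mathbf Z_K$ such that $ab+n$ is a square for all $a\neq b$ in $A$. Then*
$$|A|\le\kappa_2(d+\omega)\bigl(\log 2(d+\omega)\bigr)^4 .$$

For positive rational integers, Bugeaud and Dujella [BD] obtained a bound independent of $k$. With the help of a linear form in logarithms, we extend this to $\mathbf Z_K$.

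**Theorem 4.** *For every $k\ge2$, every subset of $\mathbf Z_K$ with property $D_k$ has at most $(2d)^{\kappa_3}$ elements.*

Since Theorem 2 is uniform in $K$, it can be combined with a specialization. For recent work on polynomial rings over a field, see [TY].

**Corollary 5.** *Let $\mathcal O$ be an integral domain of characteristic zero, finitely generated over $\mathbf Z$. The subsets of $\mathcal O$ with property $D_k$ have cardinality bounded in terms of $\mathcal O$ and $k$.*

**Example.** Let $m\ge2$ and let $K$ be generated by the numbers $\sqrt{2^j+1}$ with $3\le j\le 2m-1$. Then $d\le 2^{2m-3}$, and $\{2,4,\dots,2^m\}$ is a Diophantine $m$-tuple of $\mathbf Z_K$ with $m>\frac12\log_2 d$. So the dependence on the degree cannot be removed. We do not know the true order of growth, nor whether there is a bound independent of $S$ for a fixed field $K$.

We prove Theorem 2 by attaching to each element of $A$ the places at which it is large, and by working at one such place $v$ at a time. The place $v$ may carry only a fraction about $1/s$ of the height, and we have no analytic information at the other places. We make up for this by using all the products of about $\log s$ radicals. An interpolation determinant, as in Bombieri and Pila [BP] and Heath-Brown [HB], then bounds the number of elements of comparable heights (§5). The Thue–Siegel principle [Bo] excludes elements of widely different heights (§6). It takes the place of the Padé approximations of Rickert [Ri] and Bennett [Be], which are the usual tool over $\mathbf Z$.

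For a place $w$ of $K$, the absolute value $|\cdot|_w$ extends the usual or the $p$-adic absolute value of $\mathbf Q$. We put $\nu_w=[K_w:\mathbf Q_w]/d$, so that for $x\in K^\times$,
$$\sum_w\nu_w\log|x|_w=0,\qquad \mathrm h(x)=\sum_w\nu_w\log\max\{1,|x|_w\}.$$
If $w$ is archimedean, we put $\delta_w=1$ and $t_w=2$; in this case $\nu_w\ge 1/(2s)$. If $w$ is finite, we put $\delta_w=0$ and $t_w=|k|_w^{-2}$. Finally,
$$H_0=\sum_w\nu_w\log t_w=\log(2k^2)\ge3\log2 .$$

## 2. Tools

We first introduce the algebraic functions used in both halves of the proof and count their zeros (Lemma 8). We then recall Siegel's lemma (Lemma 9) and two classical lower bounds (Proposition 11). The latter serve only for Theorem 4.

### 2.1. Products of binomial series

Let $r\ge1$ and let $\alpha_0,\dots,\alpha_r$ be distinct elements of $K^\times$. For $1\le i\le r$, put
$$g_i(X)=\frac{1+\alpha_iX}{1+\alpha_0X},\qquad f_i(X)=(1+\alpha_iX)^{1/k}(1+\alpha_0X)^{-1/k}\in K[[X]].$$
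For $\mathbf e\in\{0,\dots,k-1\}^r$, put $f^{\mathbf e}=f_1^{e_1}\cdots f_r^{e_r}$.

If $n$ is an integer with $|n|\le k$, then $\binom{n/k}{j}$ has modulus at most $1$, and its product with $k^{2j}$ is an integer. Each of $f^{\mathbf e}$ and $1/f^{\mathbf e}$ is a product of $2r$ binomial series with such exponents. Moreover, $j$ is an ordered sum of $2r$ nonnegative integers in at most $2^{j+2r}$ ways. Hence the coefficient $c_j$ of $X^j$ in $f^{\mathbf e}$ or in $1/f^{\mathbf e}$ satisfies, at every place $w$,
$$|c_j|_w\le 4^{r\delta_w}\Bigl(t_w\max_i|\alpha_i|_w\Bigr)^j. \tag{6}$$
In particular, for any place $v$, these series converge on the disc
$$\mathcal D_v=\{x\in K_v \;:\; t_v\max_i|\alpha_ix|_v<1\}.$$
For $x\in K$ with $1+\alpha_0x\ne0$, we also have
$$\mathrm h(g_i(x))\le \mathrm h(\alpha_0)+\mathrm h(\alpha_i)+2\mathrm h(x)+2\log2. \tag{7}$$

**Lemma 8.** *The $k^r$ series $f^{\mathbf e}$ are linearly independent over $K_v(X)$. A nontrivial linear combination of them with coefficients in $K_v$ has at most $rk^r$ zeros in $\mathcal D_v$.*

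*Proof.* Let $\Omega$ be an algebraic closure of $K_v$, and let $\mu_k\subset\Omega$ be the group of $k$-th roots of unity. The function $g_i$ has a simple zero at $-1/\alpha_i$, where the other $g_j$ have neither a zero nor a pole. By Kummer theory, $\Omega(X,f_1,\dots,f_r)$ has degree $k^r$ over $\Omega(X)$. This gives the first assertion.

Let the $c_{\mathbf e}\in K_v$ be not all zero. By the same independence over $\Omega(X)$, the product
$$\prod_{\zeta\in\mu_k^r}\ \sum_{\mathbf e}c_{\mathbf e}\,\zeta_1^{e_1}\cdots\zeta_r^{e_r}f^{\mathbf e}$$
is nonzero. As a polynomial in $f_1,\dots,f_r$ it is invariant under $\mu_k^r$, so it is a polynomial in $g_1,\dots,g_r$ of total degree at most $rk^r$. Multiplying by $(1+\alpha_0X)^{rk^r}$, we get a nonzero polynomial in $X$ of degree at most $rk^r$. It vanishes at each zero of $\sum c_{\mathbf e}f^{\mathbf e}$ in $\mathcal D_v$. $\square$

### 2.2. Estimates involving heights

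The next statement follows from the relative Siegel lemma of Bombieri and Vaaler [BG, Theorem 2.9.19].

**Lemma 9.** *Consider $M\ge1$ linear forms in $N\ge 2dM$ variables with coefficients in $K$. Suppose that the coefficients $c_1,\dots,c_N$ of each form satisfy*
$$\sum_w\nu_w\log\max\{1,|c_1|_w,\dots,|c_N|_w\}\le V.$$
*Then the forms have a nontrivial common zero in $\mathbf Z^N$ whose coordinates have modulus at most $\sqrt N\exp V$.*

For $W\in K[X]$, let $\|W\|_w$ be the sum of the absolute values of the coefficients if $w$ is archimedean, and their maximum if $w$ is finite. These norms are submultiplicative.

Suppose that $W\neq0$ has leading coefficient $c$ and vanishes to order $m$ at $x\in K$. The Mahler measure and Gauss's lemma give $\|W\|_w\ge|c|_w\max\{1,|x|_w\}^m$ for every $w$. Therefore
$$m\,\mathrm h(x)\le\sum_w\nu_w\log\|W\|_w. \tag{10}$$

### 2.3. Two lower bounds

Part (i) below is a weak form of Dobrowolski's theorem [Do]. Part (ii) is a weak form of Matveev's theorem [Ma], applied to a linear form in $\log\eta$ and $\log(-1)$.

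**Proposition 11.** *Let $\eta\in\mathbf C^\times$ be algebraic of degree at most $d$.*

(i) *If $\eta$ is not a root of unity, then $\mathrm h(\eta)\ge \kappa_4d^{-2}$.*

(ii) *If $\eta^k\ne1$, then $\log|\eta^k-1|\ge-\kappa_5d^4\max\{1,\mathrm h(\eta)\}\log k$.*

## 3. Cross-ratios

Let $A\subset\mathbf Z_{K,S}$ have property $D_k$. It is enough to treat finite sets $A$. Remove from $A$ the square roots of $-1$, and then one element of each pair $\{a,-1/a\}$ contained in $A$. At least $(|A|-2)/2$ elements remain. So, in proving Theorems 2 and 4, we may assume that $ab+1\neq0$ for all $a,b\in A$, distinct or not.

Let $\mathcal A\subset K^\times$ and $\mathcal X\subset K$. We call the pair $(\mathcal A,\mathcal X)$ *admissible* if, for all $\alpha,\alpha'\in\mathcal A$ and $x,x'\in\mathcal X$, we have $1+\alpha x\ne0$ and
$$\frac{(1+\alpha x)(1+\alpha'x')}{(1+\alpha x')(1+\alpha'x)}\quad\text{is a $k$-th power in }K. \tag{12}$$
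This quotient does not change when the four variables are replaced by their inverses. Hence, if $A'$ and $A''$ are disjoint subsets of $A$, the sets $\{1/a : a\in A'\}$ and $\{1/b : b\in A''\}$ form an admissible pair.

Take an admissible pair, and form the series of §2.1 with $\alpha_0,\dots,\alpha_r\in\mathcal A$. Let $x,y\in\mathcal X\cap\mathcal D_v$. The $k$-th power of $f_i(x)/f_i(y)\in K_v$ is $g_i(x)/g_i(y)$, which is one of the quotients (12). Thus
$$f_i(x)/f_i(y)=\zeta_i\eta_i\qquad\text{with }\eta_i\in K^\times,\ \zeta_i\in K_v,\ \zeta_i^k=1. \tag{13}$$
Whenever $f^{\mathbf e}(x)/f^{\mathbf e}(y)$ lies in $K$, we see by taking $k$-th powers that, at every place $w$,
$$\left|\frac{f^{\mathbf e}(x)}{f^{\mathbf e}(y)}\right|_w=\prod_{i=1}^r\left|\frac{g_i(x)}{g_i(y)}\right|_w^{e_i/k}. \tag{14}$$

## 4. Choice of the parameters $R$, $T$, $L$, $Q$

Let $R$ be the least positive integer such that $2^R\ge2^{23}s^3R^2$. Put
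$$T=800sR,\qquad L=4sT^2,\qquad Q=6LRT .$$
These integers depend only on $s$, and they satisfy
$$23\le R\le\kappa_6\log2s,\qquad 2dT^2\le L\le2^{R-1},\qquad \log Q\le\kappa_7\log 2s. \tag{15}$$

## 5. An upper bound for the number of points of comparable heights

**Lemma 16.** *Let $(\mathcal A,\mathcal X)$ be an admissible pair with $|\mathcal A|\ge R+1$, all of whose elements have height at most $H$, where $H\ge H_0$. Let $v$ be a place of $K$ and let $1/(50ks)\le\theta\le1$. Suppose that there is $\rho>0$ such that*
$$t_v|\alpha x|_v\le\rho\le2^{-\delta_v}\quad(\alpha\in\mathcal A,\ x\in\mathcal X),\qquad \nu_v\log\rho\le-\theta H .$$
*Then $|\mathcal X|\le17k^2R^2/\theta$.*

*Proof.* For this proof, we adjoin the $k$-th roots of unity to $K$ and replace $v$ by a place above it, keeping the values of $s$ and $R$. This divides $\nu_v$ by at most $k$, so we now have
$$\nu_v\log\rho\le-\theta H/k.$$

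Let $r$ be the least positive integer such that $N=k^r$ is at least $17kR/\theta$. Then $N\le17k^2R/\theta$. Also $r\le R$, because $k^R\ge k^22^{R-2}\ge850k^2sR$.

Choose distinct $\alpha_0,\dots,\alpha_r\in\mathcal A$. Since $\rho<1$, we have $\mathcal X\subset\mathcal D_v$. We may assume $|\mathcal X|\ge N$. Fix $y\in\mathcal X$. For $x_1,\dots,x_N\in\mathcal X$, consider
$$\Delta=\det\left(\frac{f^{\mathbf e}(x_l)}{f^{\mathbf e}(y)}\right)_{\mathbf e,\,l}.$$
By (13), $\Delta$ lies in $K$. We shall show that $\Delta=0$.

Put $M_w=\prod_{\mathbf e}\prod_i|g_i(y)|_w^{e_i/k}$, so that $\sum_w\nu_w\log M_w=0$. By (14), at every place $w$,
$$|\Delta|_wM_w\le N^{N\delta_w}\prod_{l=1}^N\prod_{i=1}^r\max\{1,|g_i(x_l)|_w\}.$$

At the place $v$, we have $|\Delta|_vM_v=|\det(f^{\mathbf e}(x_l))|_v$. Write $f^{\mathbf e}=\sum_jc_{\mathbf e,j}X^j$ and expand:
$$\det\bigl(f^{\mathbf e}(x_l)\bigr)=\sum_{(j_{\mathbf e})}\Bigl(\prod_{\mathbf e}c_{\mathbf e,j_{\mathbf e}}\Bigr)\det\bigl(x_l^{\,j_{\mathbf e}}\bigr).$$
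Only families of pairwise distinct indices contribute, and for these $\sum j_{\mathbf e}\ge N(N-1)/2$. By (6), each term has absolute value at most $(N!\,4^{rN})^{\delta_v}\rho^{\sum j_{\mathbf e}}$. When $v$ is archimedean, we have $\rho\le1/2$, so the sum of $\rho^{\sum j_{\mathbf e}}$ over these families is at most $N!\,2^N\rho^{N(N-1)/2}$. In all cases,
$$|\Delta|_vM_v\le(2N^24^r)^{N\delta_v}\rho^{N(N-1)/2}.$$

We have $\mathrm h(g_i(x_l))\le5H$ by (7), and
$$\log(2N^24^r)=rH_0+(r+1)\log2\le2rH.$$
If $\Delta$ were nonzero, the product formula would give
$$\frac{N(N-1)}2\cdot\frac{\theta H}k\le7rNH .$$
This means $N-1\le14kr/\theta$, contrary to the choice of $N$.

So all these determinants vanish, and the matrix $(f^{\mathbf e}(x))_{\mathbf e,\,x\in\mathcal X}$ has rank less than $N$. Some nontrivial linear combination of the $f^{\mathbf e}$ therefore vanishes on $\mathcal X$. Lemma 8 yields $|\mathcal X|\le rN\le17k^2R^2/\theta$. $\square$

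## 6. On points of widely different heights

**Lemma 17.** *Let $\alpha_0,\dots,\alpha_R$ be distinct elements of $K^\times$ of height at most $H$, where $H\ge H_0$. Let $x,y\in K^\times$ be such that $(\{\alpha_0,\dots,\alpha_R\},\{x,y\})$ is admissible. Suppose that, at some place $v$,*
$$\max_i|\alpha_i|_v\le1,\qquad \nu_v\log|x|_v\le-\frac{\mathrm h(x)}{8s},\qquad \nu_v\log|y|_v\le-\frac{\mathrm h(y)}{8s}.$$
*Then $\mathrm h(x)<QH$ or $\mathrm h(y)<Q\,\mathrm h(x)$.*

The proof occupies the rest of this section. Assume that $\mathrm h(x)\ge QH$ and $\mathrm h(y)\ge Q\,\mathrm h(x)$.

Put $u=2^{\delta_v}t_v$. Since $\nu_v\log u\le H$ and $Q\ge16s$, we have
$$\nu_v\log(u|x|_v)\le-\frac{\mathrm h(x)}{16s},\qquad \nu_v\log(u|y|_v)\le-\frac{\mathrm h(y)}{16s}. \tag{18}$$
In particular, $u|x|_v$ and $u|y|_v$ are at most $1/2$. So the series of §2.1, formed with $r=R$, converge at $x$ and at $y$.

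Put $D=\lfloor \mathrm h(y)/\mathrm h(x)\rfloor$ and $U=RTDH$. Then
$$D\ge Q\ge L,\qquad D\,\mathrm h(x)\le \mathrm h(y)\le2D\,\mathrm h(x),\qquad U\le\frac{\mathrm h(y)}{6L}. \tag{19}$$

### 6.1. The auxiliary function

With the notation of (13), the map $\mathbf e\mapsto\prod_i\zeta_i^{e_i}$ is a homomorphism from $(\mathbf Z/k\mathbf Z)^R$ to a group of order at most $k$. Its kernel has at least $k^{R-1}\ge L$ elements. Hence there is a set $E\subset\{0,\dots,k-1\}^R$ with $|E|=L$ such that
$$f^{\mathbf e}(x)/f^{\mathbf e}(y)\in K\qquad(\mathbf e\in E).$$

We look for polynomials $P_{\mathbf e}\in\mathbf Z[X]$ of degree less than $D$, not all zero, such that
$$\Phi(X,Y)=\sum_{\mathbf e\in E}P_{\mathbf e}(X)\frac{f^{\mathbf e}(X)}{f^{\mathbf e}(Y)}=\sum_{i,j\ge0}\varphi_{ij}X^iY^j$$
satisfies $\varphi_{ij}=0$ whenever $i<TD$ and $j<T$.

These are $T^2D$ linear equations in $LD\ge2dT^2D$ unknowns. By (6), their coefficients are bounded at each place $w$ by
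$$16^{R\delta_w}\Bigl(t_w\prod_{i=0}^R\max\{1,|\alpha_i|_w\}\Bigr)^{2TD}.$$
So Lemma 9 applies with $V=R\log16+2TD(R+2)H\le3U$. As $\log\sqrt{LD}\le U$, we obtain polynomials $P_{\mathbf e}$ whose coefficients have modulus at most $\exp(4U)$.

### 6.2. The derivatives

Write $\partial_\mu=\frac1{\mu!}(\partial/\partial X)^\mu$, and put
$$\Pi=\prod_{i=0}^R(1+\alpha_iX),\qquad \Pi_i=\frac{\alpha_i\Pi}{1+\alpha_iX},\qquad P_{\mathbf e,\mu}=\frac{\Pi^\mu\,\partial_\mu(P_{\mathbf e}f^{\mathbf e})}{f^{\mathbf e}}.$$
By Taylor's formula, $P_{\mathbf e,\mu}$ is the coefficient of $Z^\mu$ in
$$P_{\mathbf e}(X+\Pi Z)\prod_{i=1}^R(1+\Pi_iZ)^{e_i/k}(1+\Pi_0Z)^{-e_i/k}.$$
It is therefore a polynomial in $K[X]$ of degree less than $D+\mu R$.

The norms $\|\Pi\|_w$ and $\|\Pi_i\|_w$ are at most
$$C_w=\prod_{i=0}^R2^{\delta_w}\max\{1,|\alpha_i|_w\}.$$
Each $\|\partial_jP_{\mathbf e}\|_w$ is at most $(2^D\exp 4U)^{\delta_w}$. The exponent $\mu$ can be distributed among the $2R+1$ factors in at most $2^{\mu+2R}$ ways. Hence, for $0\le\mu\le2D$,
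$$\|P_{\mathbf e,\mu}\|_w\le B_w,\quad\text{where } B_w=(2^D4^R\exp4U)^{\delta_w}(t_wC_w)^{2D}\quad\text{and}\quad\sum_w\nu_w\log B_w\le5U. \tag{20}$$

### 6.3. The order of vanishing at $x$

We use a Wronskian, as in Roth's lemma. Let $q\le L$ be the number of nonzero polynomials $P_{\mathbf e}$. By Lemma 8, the corresponding $q$ series $P_{\mathbf e}f^{\mathbf e}$ are linearly independent over $K_v$. So their Wronskian is nonzero. It can be written
$$\det\bigl(\partial_j(P_{\mathbf e}f^{\mathbf e})\bigr)_{\mathbf e,\ 0\le j<q}=W\cdot\Pi^{-q(q-1)/2}\prod_{P_{\mathbf e}\neq0}f^{\mathbf e},\qquad W=\det(P_{\mathbf e,j})\in K[X].$$

Since $\Pi$ and the $f^{\mathbf e}$ do not vanish at $x$, the Wronskian and $W$ have the same order $m$ at $x$. From (10) and (20) we get
$$m\,\mathrm h(x)\le q\log q+5qU\le6LU=QDH,$$
so that $m\le D$.

The function $\Phi(X,y)$ is a nontrivial linear combination of these $q$ series. Substituting it for one of them multiplies the Wronskian by a nonzero constant. Consequently, its order $\mu$ at $X=x$ satisfies $\mu-(q-1)\le m$, whence $\mu<2D$. By the choice of $E$,
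$$\xi=\Pi(x)^\mu\,(\partial_\mu\Phi)(x,y)=\sum_{\mathbf e\in E}P_{\mathbf e,\mu}(x)\frac{f^{\mathbf e}(x)}{f^{\mathbf e}(y)}$$
is a nonzero element of $K$.

### 6.4. The product formula

For $w\ne v$, the second expression for $\xi$, together with (14) and (20), gives
$$|\xi|_w\le L^{\delta_w}B_w\max\{1,|x|_w\}^{3RD}\prod_{i=1}^R\max\left\{1,\left|\frac{g_i(x)}{g_i(y)}\right|_w\right\}.$$
The right side is at least $1$ at every place, including $v$. By (7), both $g_i(x)$ and $g_i(y)$ have height at most $3\mathrm h(y)$. Using (19), we find
$$\sum_{w\ne v}\nu_w\log|\xi|_w\le6U+9R\,\mathrm h(y). \tag{21}$$

At the place $v$ we use the expansion
$$(\partial_\mu\Phi)(x,y)=\sum_{i\ge\mu,\ j\ge0}\varphi_{ij}\binom i\mu x^{i-\mu}y^j .$$
By (6), the term of index $(i,j)$ has absolute value at most
$$(LD\,16^R\exp4U)^{\delta_v}\,u^\mu\,(u|x|_v)^{i-\mu}(u|y|_v)^j .$$
It vanishes unless $i-\mu\ge(T-2)D$ or $j\ge T$. In the archimedean case, summing the geometric series costs a factor at most $8$. We also have $|\Pi(x)|_v\le2^{(R+1)\delta_v}$, and
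$$\log(8LD\,16^R)+2DH+2D(R+1)\log2\le U.$$
So (18) and (19) give
$$\nu_v\log|\xi|_v\le5U-\frac{\min\{(T-2)D\,\mathrm h(x),\;T\,\mathrm h(y)\}}{16s}\le5U-\frac{T\,\mathrm h(y)}{64s}\le5U-12R\,\mathrm h(y). \tag{22}$$

Adding (21) and (22), we obtain $3R\,\mathrm h(y)\le11U$. This contradicts (19), and Lemma 17 is proved. $\square$

## 7. About the elements of small height

Let $A_0$ be the set of elements of $A$ of height at most $4H_0$. Northcott's theorem would bound $|A_0|$, but not by a polynomial in $d$. We apply Lemma 16 instead, in a disc where these elements accumulate.

**Lemma 23.** *We have $|A_0|\le\kappa_8k^2sR^2H_0$.*

*Proof.* Put $N=|A_0|$. We may assume $N>\max\{512,\,2R+2\}$. Embed $K$ in $\mathbf C$ by means of an archimedean place $v$. The sets $A_0$ and $\{-1/a : a\in A_0\}$ are disjoint. We call them the two halves of their union $\mathcal P$.

Among the closed discs centred at a point of $\mathcal P$ and containing at least $N/512$ points of $\mathcal P$, choose one of least radius. Let $z$ be its centre and $\ell>0$ its radius.

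A closed square of side $\ell/2$ has diameter less than $\ell$, so it contains fewer than $N/512$ points of $\mathcal P$. The closed disc of centre $z$ and radius $4\ell$ is covered by $256$ such squares. It therefore contains fewer than $N/2$ points of $\mathcal P$.

One half $\mathcal P'$ of $\mathcal P$ has at least $N/1024$ points within distance $\ell$ of $z$. In the other half we can choose distinct points $q_0,\dots,q_R$ with $|q_i-z|>4\ell$. Put
$$\mathcal A=\Bigl\{\frac1{z-q_i} : 0\le i\le R\Bigr\},\qquad \mathcal X=\{p-z : p\in\mathcal P',\ |p-z|\le\ell,\ pq_i\ne-1\text{ for all }i\}.$$

For $\alpha=1/(z-q)$ and $x=p-z$ we have $1+\alpha x=(p-q)/(z-q)$. So the quotient (12) becomes
$$\frac{(p-q)(p'-q')}{(p'-q)(p-q')}.$$
Here $\{p,q\}=\{b,-1/a\}$ with $a\neq b$ in $A$, and $p-q=\pm(ab+1)/a$, the sign depending only on which half is $\mathcal P'$. The signs and the denominators cancel in the quotient. Hence the pair $(\mathcal A,\mathcal X)$ is admissible.

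All its elements have height at most $8H_0+\log2\le9H_0$. Since $\nu_v\ge1/(2s)$, Lemma 16 applies with
$$H=9H_0,\qquad\rho=\frac12,\qquad\theta=\frac1{27sH_0}\ge\frac1{50ks}.$$
It gives $N/1024-(R+1)\le|\mathcal X|\le459k^2sR^2H_0$. $\square$

## 8. Privileged places

For $a\in A\setminus A_0$ and $v\in S$, define the weight
$$\lambda_v(a)=\begin{cases}\nu_v\log|a|_v\,/\,\mathrm h(a)&\text{if }|a|_v\ge t_v^2,\\ 0&\text{otherwise.}\end{cases}$$
For $1/(8s)\le\theta\le1$, put
$$A(v,\theta)=\{a\in A\setminus A_0 : \lambda_v(a)\ge\theta\}.$$

Since $a$ is an $S$-integer, only the places of $S$ contribute to $\mathrm h(a)$. Those with $|a|_v<t_v^2$ contribute at most $2H_0<\mathrm h(a)/2$. So the weights of $a$ add up to at least $1/2$, and those which are at least $1/(4s)$ add up to at least $1/4$.

Let $\Theta$ be the set of powers of $2$ in the interval $[1/(8s),1]$. Each weight which is at least $1/(4s)$ lies in $[\theta,2\theta)$ for some $\theta\in\Theta$. Summing over $a$, we obtain
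$$|A\setminus A_0|\le8\sum_{v\in S}\sum_{\theta\in\Theta}\theta\,|A(v,\theta)|. \tag{24}$$

**Lemma 25.** *Apart from at most $R+1$ elements, the elements of $A(v,\theta)$ have their heights in a union of at most $2\lceil\log_2Q\rceil$ intervals of the form $[H/2,H]$.*

*Proof.* We may assume $|A(v,\theta)|>R+1$. Let $a_0,\dots,a_R$ be $R+1$ elements of $A(v,\theta)$ of smallest heights, and let $H_1$ be the largest of these heights. The heights of the other elements lie in $[H_1,QH_1]$ or exceed $QH_1$.

If the second case occurs, let $b$ be an element of least height among those with height exceeding $QH_1$, and let $b'$ be any other of them. Lemma 17, applied with $\alpha_i=1/a_i$, $x=1/b$ and $y=1/b'$, shows that $\mathrm h(b')<Q\,\mathrm h(b)$.

Each of $[H_1,QH_1]$ and $[\mathrm h(b),Q\,\mathrm h(b)]$ is covered by $\lceil\log_2Q\rceil$ intervals of the required form. $\square$

**Lemma 26.** *For any $H$, at most $70k^2R^2/\theta$ elements of $A(v,\theta)$ have their height in $[H/2,H]$.*

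*Proof.* Suppose that there are more than $R+1$ such elements, so that $H>4H_0$. Let $\mathcal A$ consist of the inverses of $R+1$ of them, and let $\mathcal X$ consist of the inverses of the others. This pair is admissible by §3.

For $\alpha\in\mathcal A$ and $x\in\mathcal X$ we have $|\alpha|_v\le1$ and $|x|_v\le t_v^{-2}$. Therefore
$$t_v|\alpha x|_v\le|x|_v^{1/2}\le2^{-\delta_v},\qquad\nu_v\log|x|_v^{1/2}\le-\theta H/4 .$$
Apply Lemma 16 with $\rho=\max_{x\in\mathcal X}|x|_v^{1/2}$ and with $\theta/4$ in place of $\theta$. The number of elements is at most $R+1+68k^2R^2/\theta\le70k^2R^2/\theta$. $\square$

## 9. End of the proof of Theorem 2

Lemmas 25 and 26, together with (15), give
$$\theta\,|A(v,\theta)|\le R+1+140k^2R^2\lceil\log_2Q\rceil\le\kappa_9k^2(\log2s)^3 .$$
The set $\Theta$ has at most $4+\log_2s$ elements, so (24) yields
$$|A\setminus A_0|\le\kappa_{10}k^2s(\log2s)^4 .$$
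By Lemma 23, we have $|A_0|\le\kappa_{11}k^2s(\log ks)^3$. These two bounds prove the first assertion of Theorem 2. For the second, take $k=2$ and let $S$ be the set of archimedean places, so that $s\le d$. $\square$

## 10. Large exponents: proof of Theorem 4

Let $S$ be the set of archimedean places, and let $\kappa_{12}$ be sufficiently large. For $k\le(2d)^{\kappa_{12}}$, Theorem 2 gives the result. Assume now that $k>(2d)^{\kappa_{12}}$. In particular, $\sqrt k>4H_0$.

Let $a\ne b$ be elements of $A$ of height at most $\sqrt k$. Then $ab+1=\eta^k$ with $\eta\in K^\times$ and $\mathrm h(\eta)\le3/\sqrt k$. By Proposition 11 (i), $\eta$ is a root of unity, and hence so is $ab+1$. The field $K$ contains at most $2d^2$ roots of unity. Fixing $a$, we see that at most $2d^2+1$ elements of $A$ have height at most $\sqrt k$.

Every other element $a$ is an algebraic integer, so $\log|a|_v\ge\mathrm h(a)$ for some $v\in S$. Then $a$ belongs to $A(v,1/(2s))$. The bound in Lemma 25 does not involve $k$, so only Lemma 26 has to be replaced. We use the comparison of four elements which underlies Gyarmati's gap principle [Gy]; see also [GS].

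Suppose that four distinct elements $a,a',b,b'$ of $A(v,1/(2s))$ have heights exceeding $\sqrt k$ and lying in $[H/2,H]$. Their absolute values at $v$ are at least $\max\{4,\exp(H/4d)\}$. There is $\eta\in K^\times$ with
$$\eta^k=\frac{(ab+1)(a'b'+1)}{(ab'+1)(a'b+1)}=1+\frac{(a-a')(b-b')}{(ab'+1)(a'b+1)}.$$
It satisfies $\mathrm h(\eta)\le12H/k$ and
$$0<|\eta^k-1|_v\le4\left|\frac1a-\frac1{a'}\right|_v\left|\frac1b-\frac1{b'}\right|_v\le16\exp\Bigl(-\frac H{2d}\Bigr).$$
Proposition 11 (ii) gives
$$\frac H{2d}\le\log16+\kappa_5d^4\Bigl(1+\frac{12H}k\Bigr)\log k .$$
Dividing by $H\ge\sqrt k$, we get $\sqrt k\le\kappa_{13}d^5\log k$. This is false when $\kappa_{12}$ is large enough.

So each interval of Lemma 25 accounts for at most three of these elements, and
$$|A|\le2d^2+1+d\bigl(R+1+6\lceil\log_2Q\rceil\bigr)\le\kappa_{14}d^2 .\qquad\square$$

## 11. Proofs of the corollaries

### 11.1. Proof of Corollary 3

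In the field $K'=K(\sqrt n)$, let $S$ consist of the archimedean places and the places dividing $n$. Then $s\le2(d+\omega)$. The numbers $a/\sqrt n$, for $a\in A$, are $S$-integers of $K'$. They form a set with property $D_2$, because
$$\frac a{\sqrt n}\cdot\frac b{\sqrt n}+1=\frac{ab+n}{(\sqrt n)^2}.$$
Theorem 2 gives the bound. $\square$

### 11.2. Proof of Corollary 5

Apply Noether normalization to $\mathcal O\otimes\mathbf Q$ and clear denominators. We obtain an integer $N\ge1$ and algebraically independent elements $z_1,\dots,z_q$ of $\mathcal O[1/N]$ such that $\mathcal O[1/N]$ is a finite module over $B=\mathbf Z[1/N][z_1,\dots,z_q]$. Suppose that it is generated by $M$ elements.

Let $A$ be a finite subset of $\mathcal O$ with property $D_k$, and let $\Delta$ be the product of the differences of its distinct elements. An integral equation of least degree for $\Delta$ over $B$ has a nonzero constant term $c$, and $\Delta$ divides $c$ in $\mathcal O[1/N]$.

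Choose a point of $\mathbf Z^q$ at which $c$ does not vanish. Evaluation at this point is a homomorphism $B\to\mathbf Z[1/N]$. By integrality, it extends to a homomorphism $\psi:\mathcal O[1/N]\to\overline{\mathbf Q}$. Since $\psi(\Delta)\ne0$, the map $\psi$ is injective on $A$.

The image of $\psi$ is integral over $\mathbf Z[1/N]$ and generates a number field $K$ of degree at most $M$. It therefore lies in $\mathbf Z_{K,S}$, where $S$ consists of the archimedean places and those dividing $N$. Here $s\le M(1+\log_2N)$. Theorem 2, applied to $\psi(A)\setminus\{0\}$, bounds $|A|$ in terms of $M$, $N$ and $k$. $\square$
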